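# Instability and small-data blow-up for wave–Klein–Gordon systems of gravitational type in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The wave–Klein–Gordon model of LeFloch–Ma, Wang and Ionescu–Pausader is globally stable in three space dimensions. We show that this fails in two. For $\Box u=|v|^2$, $\Box v+v=2uv$ with compactly supported data, no solution with $v\not\equiv0$ satisfies even weak dispersive bounds. Every solution with nonzero charge blows up, and for data of size $\varepsilon$ the logarithm of the lifespan is of exact order $\varepsilon^{-2}$. We also show that Minkowski space is unstable under translation-invariant perturbations for the Einstein equations with a complex massive scalar field.

## 1. Introduction

### The problem and previous results

Let $\Box=\partial_t^2-\Delta$. The system

$$\Box u=a^{\alpha\beta}\partial_\alpha v\,\partial_\beta v+d\,v^2,\qquad \Box v+v=u\,(b^{\alpha\beta}\partial_\alpha\partial_\beta v+e\,v)\tag{1.1}$$

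with constant coefficients is the standard model for a self-gravitating massive field. In three space dimensions, small localized data give global decaying solutions for every choice of coefficients. This is due to LeFloch–Ma [2], Wang (see [3]) and Ionescu–Pausader [3]. We ask whether the same holds in two dimensions.

The closest two-dimensional results are all positive.

- Ma [1] proved global existence for weakly coupled systems. He excludes sources quadratic in $v$, and the terms $uv$ and $u\,\partial^2v$.
- Ma [4] allowed general sources quadratic in $v$, when $u$ acts back on $v$ through a null form in $\partial u$.
- Dong–Wyatt [5] proved global existence for $\Box u=v^2$, $\Box v+v=P^{\alpha\beta}\partial_\alpha u\,\partial_\beta u$ without a null condition. They also treated $\Box u=P^\alpha\partial_\alpha(v^2)$, $\Box v+v=u^2$.
- Stingo [6], Ifrim–Stingo [7] and Dong [8] obtained global or almost global solutions for null-form couplings.

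None of these allows both a source like $v^2$ and feedback through the undifferentiated $u$, as in (1.1). The earlier small-data blow-up results that I know in this setting come from the self-interaction of a single field [9, 10, 11].

For the Einstein–Klein–Gordon equations, Minkowski space is stable under asymptotically flat perturbations [12]. In vacuum it is stable under translation-invariant perturbations, by Huneau [13]. The translation-invariant problem with massive matter is mentioned as motivation in [1], but is not treated there. Chen–Zhou [14] studied global regularity in cylindrical symmetry.

### New results

We work in $\mathbb R^{1+2}$ and write $r=|x|$. Data are smooth, given at $t=t_0\ge2$, and supported in $r\le t_0-1$. After a time translation this covers all compactly supported data. Solutions are supported in $\mathcal K=\{t\ge t_0,\ r\le t-1\}$.

Write $s=\sqrt{t^2-r^2}$ and $(t,x)=sy$, where $y$ lies on the unit hyperboloid $\mathbb H$. The Laplacian of $\mathbb H$ is $\Delta_{\mathbb H}=L_1^2+L_2^2-\partial_\theta^2$, with $L_a=t\partial_a+x^a\partial_t$.

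Consider

$$\Box u=|v|^2,\qquad \Box v+v=2uv,\tag{1.2}$$

with $u$ real and $v$ real or complex. For real $v$ this is a case of (1.1). It conserves the energy and the charge,

$$H=\int\Big[\tfrac12\big(|\partial u|^2+|\partial v|^2+|v|^2\big)-u|v|^2\Big]dx,\qquad Q=\operatorname{Im}\int\bar v\,v_t\,dx .$$

**Theorem 1 (no dispersive solutions).** Let $(u,v)$ be a global solution of (1.2). Suppose that for some $\delta\in(0,1)$ and all large $s$,

$$u\le\tfrac12-\delta,\qquad s^2|v|^2+|\Delta_{\mathbb H}u|\le Cs^{1-\delta}.\tag{1.3}$$

Then $v\equiv0$.

Free fields, and the solutions constructed in [1], satisfy (1.3) with almost a full power of $s$ to spare. No derivative of $v$ appears in (1.3), so any phase correction is allowed.

**Theorem 2 (blow-up and sharp lifespan).** Let $w=(u,v)$ solve (1.2) on the maximal interval $[t_0,T_*)$. Put $\mathcal A=\|w(t_0)\|_{H^1}^2+\|w_t(t_0)\|_{L^2}^2+|H|$.

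1. If $T_*=\infty$, then $T^{-1}\int_{t_0}^T\|v\|_{L^2}^2\,dt\to0$.
2. If $Q\ne0$, then $T_*\le32t_0\exp(C\mathcal A^3/Q^4)$ with an absolute constant $C$, and $\sup u=+\infty$.
3. For $\varepsilon$ times a fixed datum with $Q\neq0$, and small $\varepsilon>0$,
$$e^{c/\varepsilon^2}\le T_*\le e^{C/\varepsilon^2},$$
where $c,C>0$ depend on the datum.

The next system is a real scalar case of (1.1). For it, even boundedness fails.

**Theorem 3.** Let $u$ have zero data and let $v$ have any nonzero real data. Then

$$\Box u=v_t^2,\qquad \Box v+v=-2u\,v_{tt}\tag{1.4}$$

has no global smooth solution with $u$ and $v$ bounded.

Finally, consider the Einstein equations in $3+1$ dimensions with a complex massive field:

$$\operatorname{Ric}(\hat g)=\operatorname{Re}(d\phi\otimes d\bar\phi)+\tfrac12|\phi|^2\hat g,\qquad \nabla^\alpha\nabla_\alpha\phi=\phi .\tag{1.5}$$

Fix a nonzero real radial $\varphi\in C_c^\infty(\mathbb R^2)$ supported in the unit disc. On $\Sigma=\mathbb R^3$, with future unit normal $n$, take

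$$h=\frac{dr^2}{1-\mu(r)}+r^2d\theta^2+dz^2,\qquad k=0,\qquad \phi=\varepsilon\varphi,\qquad n\phi=i\varepsilon\varphi,\tag{1.6}$$

where $\mu(0)=0$ and $\mu'=\varepsilon^2r\big(2\varphi^2+(1-\mu)\varphi'^2\big)$.

The scalar curvature of $h$ is $\mu'/r$, so this equation is the Hamiltonian constraint. The momentum constraint holds because $\operatorname{Re}(\overline{n\phi}\,d\phi)=0$. The data are smooth and $\mu=O(\varepsilon^2)$. Outside a cylinder they are flat, with a small deficit angle.

**Theorem 4 (instability of Minkowski space).** Let $\varepsilon>0$ be small. In the maximal globally hyperbolic development of (1.6), let $Z$ be the Killing field extending $\partial_z$. Let $\Gamma$ be the geodesic normal to $\Sigma$ at the origin. If $\Gamma$ is defined at proper time $\tau\ge C$, then

$$\sup_{J^+(\Sigma)\cap J^-(\Gamma(\tau))}|Z|\ \ge\ c\,(\varepsilon^2\log\tau)^{1/4},$$

where $c,C>0$ depend only on $\varphi$. Hence either $\Gamma$ is future incomplete or $|Z|$ is unbounded, although $|Z|=1$ on $\Sigma$.

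I do not claim finite-time blow-up for (1.2) when $Q=0$. Theorems 3 and 4 do not decide between breakdown and unbounded growth, and Theorem 4 needs a complex field.

### Method

The key idea of [1] is a normal form on hyperboloids. Non-integrable terms in the Klein–Gordon energy identity are absorbed into a modified energy. The remaining error is integrable even when higher derivatives grow [1, §§3, 6].

Ma uses this to bound the massive field from above. We use it to bound the field from below: the field cannot die out (§3). We also borrow a supporting device. Normal derivatives of the wave are estimated by tangential ones through the equation [1, §7.1].

Hardy's inequality in time, which resembles the integration across the foliation in [1, §2.4], leads to an inequality (§2) showing that, in two dimensions, a positive source that does not die out radiates infinite energy. This contradiction proves Theorem 1. In Theorems 2–4, an exact conservation law takes the place of the modified energy.

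Positivity of the fundamental solution is used as in John [9]. Section 4 uses Levine's concavity method [15] to obtain a priori bounds, as in Cazenave [16]. Section 6 uses Thorne's C-energy [17].

Unlabelled norms are $L^2$ norms or operator norms.

## 2. An infrared inequality

**Lemma 5.** Let $u$ be smooth for $t_0\le t\le T$ and supported in $\mathcal K$, with $\Box u=f\ge0$. Let $u_{\rm lin}$ be the free wave with the same data. Put

$$M(\lambda)=\int_{t_0}^\lambda\!\!\int f\,dx\,dt,$$

and $M(\lambda)=0$ for $\lambda\le t_0$. Then, for $r<t$,

$$u-u_{\rm lin}\ \ge\ \frac{M((t-r)/2)}{2\pi s}.\tag{2.1}$$

For $T\ge 8t_0$, with an absolute constant $C$,

$$\int_{t_0}^{T/8}\Big(\frac{M(\lambda)}\lambda\Big)^2\frac{d\lambda}\lambda\ \le\ \frac CT\int_{t_0}^T\|u_t\|^2dt+C\|\partial u(t_0)\|^2.\tag{2.2}$$

If $u$ is global and the right side of (2.2) stays bounded, then $M(\lambda)=o(\lambda)$.

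*Proof.* Let $U=u-u_{\rm lin}$, extended by zero to $t<t_0$. With $X=(t,x)$ and $|\cdot|_m$ the Minkowski length,

$$U(X)=\frac1{2\pi}\int_{J^-(X)\cap\mathcal K}\frac{f(X')}{|X-X'|_m}\,dX'.$$

Both $X'$ and $X-X'$ are future causal, so $|X-X'|_m\le|X|_m=s$. If $X'\in\mathcal K$ and $t'\le(t-r)/2$, then $|x-x'|\le r+t'\le t-t'$, so $X'\in J^-(X)$. This proves (2.1).

Since $U=0$ for $t\le r$, Hardy's inequality on each line $x=\text{const}$ gives

$$4\int_{t_0}^T\|U_t\|^2dt\ge\iint_{r<t<T}\frac{U^2}{(t-r)^2}\,dx\,dt .$$

Put $q=t-r$ and keep only the region $T/2\le t\le T$, $q\le T/4$. There $s^2=q(t+r)$ and $r/(t+r)\ge1/3$. By (2.1), the right side is at least

$$\frac T{12\pi}\int_0^{T/4}\frac{M(q/2)^2}{q^3}\,dq=\frac T{48\pi}\int_{t_0}^{T/8}\frac{M(\lambda)^2}{\lambda^3}\,d\lambda .$$

Energy conservation for $u_{\rm lin}$ now gives (2.2). The last claim follows from $\int_\lambda^{2\lambda}M(l)^2l^{-3}dl\ge\frac38M(\lambda)^2/\lambda^2$. ∎

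## 3. The normal form and the proof of Theorem 1

In this section a prime denotes $\partial_s$ at fixed $y$, and $L^2$ means $L^2(\mathbb H,dy)$. We have

$$\Box=\partial_s^2+\tfrac2s\partial_s-s^{-2}\Delta_{\mathbb H},\qquad dt\,dx=s^2\,ds\,dy.$$

On a hyperboloid, $dx=s^2y^0dy$ with $y^0=t/s$. For $\psi=sv$, system (1.2) becomes

$$\psi''-s^{-2}\Delta_{\mathbb H}\psi+(1-2u)\psi=0,\qquad (s^2u')'-\Delta_{\mathbb H}u=|\psi|^2.\tag{3.1}$$

On bounded intervals of $s\ge t_0$, both unknowns have compact support. Assume (1.3) and, for contradiction, $v\not\equiv0$. Constants may depend on the solution, and $s$ is large throughout.

### Step 1. Bounds on the wave and on the energy

By (2.1), $u\ge u_{\rm lin}\ge-C$, so $u$ is bounded. By (3.1) and (1.3), $|(s^2u')'|\le Cs^{1-\delta}$. Integrating gives $|u'|\le Cs^{-\delta}$, and then $|u''|\le Cs^{-1-\delta}$.

Taylor's formula on $[s,s+l]$ gives $|u'|\le C/l+Cl\,s^{-1-\delta}$. Optimizing in $l$, we obtain

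$$|u'|\le C\alpha,\qquad|u''|\le C\alpha^2,\qquad \alpha:=s^{-(1+\delta)/2}\ge s^{-1}.\tag{3.2}$$

Note that $\alpha^2$ is integrable, while $\alpha$ is not.

Let $\mathcal E=\int\big(|\psi'|^2+s^{-2}|\nabla\psi|^2+(1-2u)|\psi|^2\big)dy$. Multiplying the equations (3.1) by $2\bar\psi'$ and $2u'$ gives

$$\frac d{ds}\Big(\mathcal E+s^2\|u'\|^2+\|\nabla u\|^2\Big)=-2s^{-3}\|\nabla\psi\|^2-2s\|u'\|^2\le0.$$

Hence $\mathcal E\le C$.

### Step 2. The frequency operator

To work with bounded operators, let $D_n=\min(-\Delta_{\mathbb H},n)$, defined by the spectral theorem. Put

$$A=1-2u+s^{-2}D_n\ge2\delta,\qquad\omega=A^{1/2}.$$

These operators are self-adjoint and depend smoothly on $s$ in norm. We have

$$\psi''+\omega^2\psi=f_n:=s^{-2}(D_n+\Delta_{\mathbb H})\psi .$$

By dominated convergence, $\|f_n\|\to0$ in $L^1_{\rm loc}(ds)$. Also $\|\psi'\|^2+\|\omega\psi\|^2\le\mathcal E\le C$. All constants below are independent of $n$.

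The map $\mathcal SX=\omega X+X\omega$ on bounded operators has the inverse

$$\mathcal S^{-1}X=\int_0^\infty e^{-l\omega}Xe^{-l\omega}\,dl.$$

This inverse is uniformly bounded and preserves self-adjointness. Put

$$B=\omega'+\omega/s,\qquad G=\mathcal S^{-1}B.$$

Since $\mathcal S\omega'=A'$,

$$\mathcal SB=A'+\tfrac2sA=\tfrac2s(1-2u)-2u'=:g .$$

The operator $D_n$ has cancelled. By (3.2), $\|g\|_\infty\le C\alpha$ and $\|g'\|_\infty\le C\alpha^2$. Differentiating $\mathcal SB=g$ and $\mathcal SG=B$ gives

$$\mathcal S(B')=g'+g/s-2B^2,\qquad \mathcal S(G')=B'+B/s-BG-GB .$$

Therefore $\|B\|+\|G\|\le C\alpha$ and $\|B'\|+\|G'\|\le C\alpha^2$.

Now set $\Theta=G-\frac1{2s}$ and $R=2\omega^{-1}\Theta$. Then $\mathcal S\Theta=\omega'$, which yields

$$\tfrac12(R+R^*)=\omega^{-1}\omega'\omega^{-1},\qquad\tfrac12(\omega^2R+R^*\omega^2)=\omega'.\tag{3.3}$$

Moreover $\omega R'=2\Theta'+2\Theta/s-2B\omega^{-1}\Theta$. Hence

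$$\|\omega R\|\le C\alpha,\qquad\|\omega R'\|\le C\alpha^2.\tag{3.4}$$

### Step 3. The modified energy

Define the oscillator action and its normal-form correction:

$$N=\langle\omega\psi,\psi\rangle+\langle\omega^{-1}\psi',\psi'\rangle,\qquad\widetilde N=N+\operatorname{Re}\langle R\psi,\psi'\rangle .$$

We have $\|\psi\|^2+\|\omega^{-1}\psi'\|^2\le CN$. By (3.4), $N/2\le\widetilde N\le2N$ for $s\ge s_1$, if $s_1$ is large.

We may choose $s_1$ with $\psi(s_1)\ne0$. Otherwise $v$ would vanish for large $t$, because $s^2\ge t$ on $\mathcal K$. Backward uniqueness would then give $v\equiv0$.

Direct differentiation gives

$$N'=\langle\omega'\psi,\psi\rangle-\langle\omega^{-1}\omega'\omega^{-1}\psi',\psi'\rangle+2\operatorname{Re}\langle\omega^{-1}\psi',f_n\rangle,$$

$$(\operatorname{Re}\langle R\psi,\psi'\rangle)'=\operatorname{Re}\big[\langle R'\psi,\psi'\rangle+\langle R\psi',\psi'\rangle-\langle\omega^2R\psi,\psi\rangle+\langle R\psi,f_n\rangle\big].$$

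By (3.3), the non-integrable terms cancel in the sum. Thus

$$\widetilde N'=\operatorname{Re}\langle R'\psi,\psi'\rangle+\operatorname{Re}\langle2\omega^{-1}\psi'+R\psi,f_n\rangle\ \ge\ -C\alpha^2\widetilde N-C\|f_n\| .$$

Gronwall's inequality gives, for all $s\ge s_1$,

$$N(s)\ge c\|\psi(s_1)\|^2-C\int_{s_1}^s\|f_n\|.\tag{3.5}$$

### Step 4. The massive field does not die out

Let $J=\operatorname{Re}\langle\omega^{-1}\psi,\psi'\rangle$, so that $|J|\le C$. Then

$$N=J'+2\langle\omega\psi,\psi\rangle-\operatorname{Re}\langle(\omega^{-1})'\psi,\psi'\rangle-\operatorname{Re}\langle\omega^{-1}\psi,f_n\rangle .$$

The operator $(\omega^{-1})'=\omega^{-1}/s-\omega^{-1}B\omega^{-1}$ is uniformly bounded. Hence $N\le J'+C\|\psi\|+C\|f_n\|$.

Integrate over $[s_1,S]$, use (3.5), and let $n\to\infty$. This gives $c(S-s_1)\le C+C\int_{s_1}^S\|\psi\|\,ds$ with $c>0$. By Cauchy–Schwarz there is $\nu>0$ such that

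$$\int_{s_1}^S\|\psi\|^2ds\ge\nu S\qquad\text{for all large }S.\tag{3.6}$$

### Step 5. Contradiction

Let $w=(u,v)$. Energy conservation between $\{t=t_0\}$ and a hyperboloid gives

$$2H=\int_{s=\rm const}\Big(|\tfrac stw_t|^2+\sum_a|t^{-1}L_aw|^2+(1-2u)|v|^2\Big)dx\ \ge\ 2\delta\int y^0|\psi|^2dy .$$

Choose $\Lambda=\max(1,2H/(\delta\nu))$. The region $y^0>\Lambda$ contributes at most $\nu S/2$ to (3.6). The rest lies in $t\le\Lambda S$. With $f=|v|^2$ in Lemma 5, this means

$$M(\Lambda S)\ge\nu S/2 .$$

On the other hand, $1-2u\ge0$ for large $t$, so $\|u_t(t)\|_{L^2(\mathbb R^2)}^2\le2H$. Lemma 5 then gives $M(\lambda)=o(\lambda)$. This contradiction proves Theorem 1. ∎

## 4. Proof of Theorem 2

Since $H^1(\mathbb R^2)\subset L^4$, system (1.2) is locally well posed in $H^1\times L^2$. A smooth solution continues as long as this norm stays bounded. We may assume $\mathcal A>0$.

**Lemma 6.** If $T$ is finite and $t_0\le T\le T_*/2$, then $\int_{t_0}^T\|w_t\|^2dt\le C\mathcal AT$ with an absolute constant $C$.

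*Proof.* Let $z=(\mathcal A+\|w\|^2)^{1/2}$, and let a prime denote $d/dt$. The equations and the definition of $H$ give

$$(zz')'=\|w_t\|^2-\|\nabla w\|^2-\|v\|^2+3\int u|v|^2\ \ge\ \tfrac52\|w_t\|^2-3\mathcal A.\tag{4.1}$$

As $|z'|\le\|w_t\|$, it follows that $zz''\ge\frac32z'^2-3\mathcal A$.

Suppose $z'(t_1)\ge\sqrt{12\mathcal A}$. Then $z'$ keeps increasing, and $zz''\ge\frac54z'^2$ for $t\ge t_1$. So $z^{-1/4}$ is positive, decreasing and concave on $[t_1,T_*)$. This forces $T_*-t_1\le4z(t_1)/z'(t_1)$.

Consequently, on $[t_0,T]$,

$$z'\le\sqrt{12\mathcal A}+4z/T .$$

Gronwall's inequality gives $z\le C\sqrt{\mathcal A}\,T$, and then $z'\le C\sqrt{\mathcal A}$. Since $|zz'(t_0)|\le\mathcal A$, integrating (4.1) proves the lemma. ∎

**Part 1** follows from Lemmas 5 and 6 with $f=|v|^2$.

**Part 2.** Let $16t_0\le T\le T_*/2$ with $T$ finite. At every time, $|Q|\le\|v\|\|v_t\|$. For $2t_0\le\lambda\le T$, Lemma 6 therefore gives

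$$|Q|\lambda/2\le M(\lambda)^{1/2}(C\mathcal A\lambda)^{1/2}.$$

So $M(\lambda)/\lambda\ge cQ^2/\mathcal A$. Inserting this in (2.2),

$$c\,\frac{Q^4}{\mathcal A^2}\log\frac T{16t_0}\le C\mathcal A .$$

This is the stated bound on $T_*$.

If $u$ were bounded on $[t_0,T_*)$, linear energy estimates would bound first $v$ and then $u$ in $H^1\times L^2$. The solution would then continue past $T_*$. Since $u\ge u_{\rm lin}$, we conclude that $\sup u=+\infty$.

**Part 3.** Here $\mathcal A\le C\varepsilon^2$ and $|Q|=c\varepsilon^2$, so Part 2 gives the upper bound.

For the lower bound, split $u=u_{\rm lo}+u_{\rm hi}$ at frequency $|\xi|=1$. Then $\|u_{\rm hi}\|\le\|\nabla u\|$. Poincaré's inequality gives $\|u\|\le Ct\|\nabla u\|$, so

$$\|u_{\rm lo}\|_\infty\le C\Big(\int_{|\xi|\le1}\frac{d\xi}{t^{-2}+|\xi|^2}\Big)^{1/2}\big(t^{-1}\|u\|+\|\nabla u\|\big)\le C\sqrt{\log t}\,\|\nabla u\| .$$

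Let $E=\frac12(\|\partial w\|^2+\|v\|^2)$. Since $\|v\|_{L^4}^2\le CE$,

$$E=H+\int u|v|^2\le H+C\sqrt{\log t}\;E^{3/2}.$$

Choose $C_0$ with $H,E(t_0)\le C_0\varepsilon^2$. By continuity, $E\le2C_0\varepsilon^2$ as long as $\varepsilon^2\log t\le c$. With Poincaré's inequality this bounds the $H^1\times L^2$ norm. Hence $T_*\ge e^{c/\varepsilon^2}$. ∎

## 5. Proof of Theorem 3

Suppose a global smooth solution has $|u|,|v|\le K$. The representation formula gives $u\ge0$. Hence $(1+2u)v_{tt}-\Delta v+v=0$ has propagation speed at most one, and the solution is supported in $\mathcal K$.

Put $E=\frac12\int\big((1+2u)v_t^2+|\nabla v|^2+v^2\big)dx$. Then $E'=\int u_tv_t^2=\frac12(\|\partial u\|^2)'$, so

$$E(t)=E(t_0)+\tfrac12\|\partial u(t)\|^2,\qquad E(t_0)>0 .\tag{5.1}$$

For $I=\int(1+2u)vv_t\,dx$ we have $|I|\le C\sqrt E\,\|v_t\|$ and

$$I'=2\int(1+2u)v_t^2-2E+2\int u_tvv_t .$$

By (5.1), the last term is at most $E+2K^2\|v_t\|^2$. Thus $E\le C\|v_t\|^2-I'$.

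Take a cutoff $0\le\chi\le1$ that equals $1$ on $[t_0,T]$, vanishes for $t\ge2T$, and has $|\chi'|\le1$. Multiply the last inequality by $\chi^2$ and integrate by parts. Use $2|\chi\chi'I|\le\frac12\chi^2E+C\|v_t\|^2$. With $f=v_t^2$ in Lemma 5, we get

$$\int_{t_0}^TE\,dt\le C+CM(2T).\tag{5.2}$$

By (2.1) at $(t,x)=(2\lambda,0)$, we have $M(\lambda)\le4\pi K\lambda$. Then (5.1) and (5.2) bound the right side of (2.2), so $M(\lambda)=o(\lambda)$. This contradicts (5.2), because $E\ge E(t_0)>0$. ∎

## 6. Proof of Theorem 4

### Step 1. Reduction

The maximal development [18] inherits the symmetries of the data. These are translation in $z$, rotation, the reflections $z\mapsto-z$ and $\theta\mapsto-\theta$, and time reversal combined with $\phi\mapsto\bar\phi$. The metric therefore has the standard polarized cylindrical form

$$\hat g=e^{-2\gamma}g+e^{2\gamma}dz^2,\qquad g=-\Omega^2d\xi\,d\eta+r^2d\theta^2,\qquad e^\gamma=|Z| .$$

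We normalize the null coordinates on the axis. Parametrize $\Gamma$ by $t$, where $dt=e^\gamma d\tau$ and $t=0$ on $\Sigma$. Label each outgoing radial null ray by the value $\xi$ of $t$ at which it meets $\Gamma$. Label each ingoing ray by $\eta$ in the same way.

Write $\xi=t-\rho$ and $\eta=t+\rho$, and let $\tau_1$ be the value of $t$ at $\Gamma(\tau)$. By time symmetry, $\Sigma$ is $\{t=0\}$. By global hyperbolicity, the coordinates cover the triangle

$$\mathcal D=\{t\ge0,\ \rho\ge0,\ \eta\le\tau_1\},$$

which, at $z=0$, lies in $J^+(\Sigma)\cap J^-(\Gamma(\tau))$.

All unknowns are smooth on $\mathcal D$. On the axis, $r=0$, $\Omega=1$ and $r_\eta=-r_\xi=\frac12$. On $\Sigma$, $\gamma=\gamma_t=r_t=0$.

With $V=e^{-2\gamma}|\phi|^2$, equations (1.5) reduce to

$$\operatorname{Ric}(g)=2d\gamma\otimes d\gamma+\operatorname{Re}(d\phi\otimes d\bar\phi)+Vg,\qquad \nabla^a\nabla_a\gamma=-\tfrac12V,\qquad\nabla^a\nabla_a\phi=e^{-2\gamma}\phi ,$$

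where $\nabla$ is now the connection of $g$. Put $F=\frac14\Omega^2rV\ge0$ and $e_\xi=2\gamma_\xi^2+|\phi_\xi|^2$, and define $e_\eta$ likewise. In coordinates,

$$r_{\xi\eta}=F,\qquad(\Omega^{-2}r_\xi)_\xi=-r\Omega^{-2}e_\xi,\qquad(\Omega^{-2}r_\eta)_\eta=-r\Omega^{-2}e_\eta,\tag{6.1}$$

$$(r\gamma_t)_t-(r\gamma_\rho)_\rho=2F,\qquad(r\phi_t)_t-(r\phi_\rho)_\rho=-r\Omega^2e^{-2\gamma}\phi.\tag{6.2}$$

### Step 2. The metric $g$ stays close to flat

On $\Sigma$ we have $r_\xi<0<r_\eta$. By (6.1), these signs persist along ingoing rays. Let $\ell=-\log(-4\Omega^{-2}r_\xi r_\eta)$. Then (6.1) gives

$$\ell_\eta=\frac{re_\eta}{r_\eta}+\frac F{|r_\xi|},\qquad-\ell_\xi=\frac{re_\xi}{|r_\xi|}+\frac F{r_\eta}.\tag{6.3}$$

On the axis $\ell=0$, and on $\Sigma$ we have $\ell=-\log(1-\mu)$. Every point of $\mathcal D$ lies on an ingoing ray from $\Sigma$ to the axis. So $0\le\ell\le C\varepsilon^2$.

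By (6.1) and (6.3),

$$0\le(\log r_\eta)_\xi\le-\ell_\xi,\qquad0\le-(\log|r_\xi|)_\eta\le\ell_\eta .$$

Integrate the first inequality up to the axis. Integrate the second back to the axis or to $\Sigma$, where $|r_\xi|=r_\eta$. We obtain, on $\mathcal D$,

$$2r_\eta,\quad-2r_\xi,\quad\Omega,\quad r/\rho\ =\ 1+O(\varepsilon^2).\tag{6.4}$$

In particular, the data for $\phi$ are supported in $\rho\le2$. By (6.2) and finite speed of propagation, $\phi=\gamma=0$ for $\xi\le-2$.

### Step 3. Positivity of $\gamma$

Let

$$W=(\sqrt r)_{\xi\eta}=\frac F{2\sqrt r}+\frac{|r_\xi|r_\eta}{4r^{3/2}}\ \ge\ c\rho^{-3/2}.$$

For a constant $\kappa\ge0$, equation (6.2) gives

$$(\sqrt r(\gamma+\kappa))_{\xi\eta}=\frac F{2\sqrt r}+W(\gamma+\kappa).$$

Let $b$ be the odd extension of $\sqrt{r(0,\cdot)}$. D'Alembert's formula on the half-line gives

$$\sqrt r\,(\gamma+\kappa)(\xi,\eta)=\frac\kappa2\big(b(\eta)-b(\xi)\big)+\iint_{D(\xi,\eta)}\Big(\frac F{2\sqrt r}+W(\gamma+\kappa)\Big)d\xi'd\eta',\tag{6.5}$$

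where $D(\xi,\eta)=\{\xi'<\xi<\eta'<\eta,\ \xi'+\eta'>0\}$. This region touches the axis at most at one corner, where $\rho^{-3/2}$ is integrable.

Suppose $\kappa>0$ and $\gamma+\kappa$ has a zero. Choose one with the least value $\eta=\eta_1$. Then $\eta_1>0$, and $\gamma+\kappa\ge0$ for $\eta\le\eta_1$.

The derivative $b'$ has a positive lower bound on $[-\eta_1,\eta_1]\setminus\{0\}$. So (6.5) gives $\gamma+\kappa\ge c'\sqrt\rho$ on the ray $\eta=\eta_1$, for some $c'>0$. This excludes a zero off the axis. It also excludes a zero on the axis, since $\gamma$ is Lipschitz.

Hence $\gamma+\kappa>0$ for all $\kappa>0$, and so $\gamma\ge0$. In particular $\tau_1\ge\tau$. Put $T=\tau/3$, which we may assume is large. Then $\{0\le t\le T,\ \rho\le t+2\}\subset\mathcal D$.

### Step 4. The source does not die out

Integrate $\ell_\rho=\ell_\eta-\ell_\xi$ in $\rho$, using (6.3) and (6.4). For $t\le T$,

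$$\int r\big(\gamma_\rho^2+|\phi_t|^2\big)d\rho\le C\varepsilon^2.\tag{6.6}$$

By (6.2), the charge $\int r\operatorname{Im}(\bar\phi\phi_t)\,d\rho$ is conserved. Initially it is at least $c\varepsilon^2$. By (6.6) and Cauchy–Schwarz, $\int r|\phi|^2d\rho\ge c\varepsilon^2$. Therefore, with $K=\sup_{\mathcal D}e^\gamma$,

$$\int F\,d\rho\ge\sigma:=c\,\varepsilon^2K^{-2}.$$

Equation (6.2) now gives $\int r\gamma_t\,d\rho\ge2\sigma t$. Put $P(\lambda)=\int_0^\lambda\!\int\gamma\,d\rho\,dt$. Since $|r_t|\le1$ and $\gamma\ge0$, integration by parts in time gives

$$\sigma t^2\le\int (r\gamma)(t,\rho)\,d\rho+P(t).$$

Integrate this over $0\le t\le\lambda$. On the support, $r\le C\lambda$ when $\lambda\ge2$. We get

$$P(\lambda)\ge c\sigma\lambda^2\qquad(2\le\lambda\le T).\tag{6.7}$$

### Step 5. Radiated energy

Let $2\le\lambda\le T/8$. Use (6.5) with $\kappa=0$ on the slice $t=T$, and integrate over $-2\le\xi\le3\lambda$.

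A point of $\operatorname{supp}\gamma$ with $t'\le\lambda$ satisfies $-2\le\xi'\le\eta'\le3\lambda$. It belongs to $D(\xi,2T-\xi)$ for all $\xi\in(\xi',\eta')$, an interval of length $2\rho'$. Hence, by (6.7),

$$\int_{-2}^{3\lambda}\sqrt r\,\gamma\,\big|_{t=T}\,d\xi\ \ge\ c\int_0^\lambda\!\!\int\rho^{-1/2}\gamma\,d\rho\,dt\ \ge\ c\sigma\lambda^{3/2}.$$

Let $Y(q)$ be the value of $\gamma$ at $t=T$, $\rho=T+2-q$. Then $Y(0)=0$, and the last inequality gives

$$\int_0^qY\ge c\sigma q^{3/2}T^{-1/2}\qquad(8\le q\le T/2).$$

Two applications of Hardy's inequality, followed by (6.6), give

$$\frac{c\sigma^2}T\log\frac T{16}\le\int_0^{T/2}\frac1{q^4}\Big(\int_0^qY\Big)^2dq\le\frac{16}9\int_0^{T/2}Y'^2\,dq\le\frac{C\varepsilon^2}T .$$

Since $\sigma=c\varepsilon^2K^{-2}$, this says $K^4\ge c\varepsilon^2\log(\tau/48)$. Theorem 4 follows. ∎
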